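# A sharp mean-field theorem for diffusions with independent random interactions: adaptive weights, spin glasses and heavy tails

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider diffusions whose pair forces are independent from edge to edge and depend measurably on the past of the two endpoints. Under a tightness condition on the row sums of the forces, any $n$ trajectories are within $Cn^3\eta$ in total variation of independent solutions of a well-posed cavity equation. Here $\eta$ is the largest influence of one edge, of order $1/N$ in exchangeable models, and the order in $\eta$ is optimal. We deduce the dynamical mean-field limit for nonlinear noisy adaptive weights of size $N^{-1/2}$, the rate $1/N$ for symmetric Langevin spin glass dynamics, and the Geman–Hwang universality conjecture for noisy networks, including Touboul's heavy-tailed version.

## 1. Introduction

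Fournier and Zhou [FZ] study the system
$$
\begin{aligned}
dX_i&=b(X_i)\,dt+\sigma(X_i)\,dB_i+\sum_{j\ne i}c_{ij}\,\phi(U_{ij})\gamma(X_i,X_j)\,dt,\\
dU_{ij}&=\alpha(X_i,X_j,U_{ij})\,dt+\beta(X_i,X_j,U_{ij})\,dW_{ij},
\end{aligned}\tag{1}
$$
with $c_{ij}=1/(N-1)$. Once the second equation is solved, the force of $j$ on $i$ is a functional of the two paths and of randomness private to the edge. We show that this structure yields a mean-field theorem even when the total force on a particle obeys no law of large numbers.

### Previous results

*Weak coupling* ($\sum_j|c_{ij}|$ bounded). The classical theory is in [Sz]. For static weights, Lacker [L] obtained the optimal rate $1/N$ for fixed marginals, and [JPS, LYZ] treat heterogeneous sparse weights. Adaptive weights are treated in [Z] (linear rules), [FZ] (nonlinear noisy rules, coupling rate $N^{-1/2}$), [CP] (nonlinear rules, general dense initial data) and [R] (a class of sparse models).

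*Strong coupling* ($c_{ij}=J_{ij}/\sqrt N$). For static weights the limit was predicted in [SZ] and proved for Gaussian couplings in [BG, G]; see also [CT]. Universality results appear in [DLZ, DG]. Other methods for dynamics driven by a fixed random matrix appear in [CCM, DGPZ, FMWW]. The best quantitative result I know for Langevin spin glasses is due to Arnese and Hu [AH]. For asymmetric i.i.d. sub-Gaussian couplings they obtain the averaged Wasserstein rate $\sqrt{n/N}$, and they prove quenched bounds under a transport inequality. Plastic strongly coupled networks are studied in physics [CA], but I know of no rigorous result for (1) in this regime.

*Sparse and heavy-tailed coupling.* Graphs of bounded mean degree are handled by local convergence [LRW]. Touboul [To] reviews the Geman–Hwang conjecture [GH] and extends it to stable tails. He proves the strong-coupling case for sub-Gaussian entries, with a logarithmic rate. Convergence for general finite-variance entries and for heavy-tailed entries is left open there.

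### What is new

- Theorem 1 covers all these regimes with one estimate of optimal order. It allows arbitrary correlation between the two forces on an edge and requires no continuity or exchangeability.
- Theorem 3 identifies the strong-coupling limit for adaptive weights, on any graph of large degree, under second-moment assumptions.
- Theorem 4 proves the limit law conjectured in [To, §2.1(A)] in all three of its regimes, for noisy networks.

The method has limits. The forces must act in the directions of the noise and be bounded given the edge randomness, so we do not recover the degenerate or unbounded cases of [FZ]. The time horizon is fixed.

The strategy is the cavity method [MPV], with interpolation in the style of Talagrand [Ta] and Lindeberg replacement. The main new tool is Lemma 5. It writes the insertion of an edge as an average of complex Girsanov shifts, with total mass governed by the mean and variance of the edge. Causality then replaces the high-temperature assumption of the static cavity method.

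## 2. Results

Fix $T>0$ and a finite set $V$. A *one-particle law* is the law of a pair $(X,B)$ of continuous processes on $[0,T]$, where $X$ takes values in a Polish space and $B$ is a $d$-dimensional Brownian motion in the filtration of $(X,B)$. Static labels may be included in the state $X$. We write $\nu^X$ for the state marginal of $\nu$.

Each $i\in V$ has a *free* one-particle law $\mu_i^0$. Each pair $e=\{i,j\}$ has an independent mark $\omega_e$, with law $\rho_e$ on a standard Borel space, and two $\mathbb R^d$-valued forces
$$
\hat h_e=\big(h_{ij}(t,X_i,X_j,\omega_e),\ h_{ji}(t,X_j,X_i,\omega_e)\big).
$$
The forces are jointly measurable and non-anticipating in the paths, and $|\hat h_e|\le r_e(\omega_e)<\infty$ for a measurable $r_e$.

Given the marks, the particle system is obtained from $\bigotimes_i\mu_i^0$ by the Girsanov transformation with drifts $\sum_jh_{ij}$. If $\mu_i^0$ comes from a strongly well-posed equation $dX=b_i\,dt+\sigma_i\,dB$, this is the unique weak solution of
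$$
dX_i=b_i(X_i)\,dt+\sigma_i(X_i)\Big(dB_i+\sum_{j\neq i}h_{ij}(t,X_i,X_j,\omega_{ij})\,dt\Big).
$$
Laws are averaged over the marks unless stated otherwise.

**Hypothesis (H).** There are $K,L\ge1$ and numbers $s_e=s_{ij}$ such that
$$
\rho_e(r_e>K)+\int_{r_e\le K}r_e^2\,d\rho_e+\sup_{t,x,y}\Big|\int_{r_e\le K}\hat h_e\,d\rho_e\Big|\le s_e,
$$
and, for every $i$,
$$
\sum_js_{ij}\le L,\qquad \sum_j\rho_{ij}(r_{ij}>K)\le\frac1{16}.
$$
Put $\eta=\max_es_e$.

This is modelled on the tightness criterion for sums of independent variables. It imposes no moment condition. With $\eta=O(1/N)$ it covers forces of size $1/N$, centred forces of size $N^{-1/2}$, symmetric stable forces of size $N^{-1/\alpha}$, and forces of size one present with probability $c/N$.

For a family $\nu=(\nu_j)_{j\in V}$ of one-particle laws, form the star with centre $i$. The centre has free law $\mu_i^0$, each leaf $j\ne i$ has free law $\nu_j$, and only the edges $\{i,j\}$ are present. Let $\Phi_i(\nu)$ be the law of $(X_i,B_i)$ in this star. The *cavity equation* is $\mu=\Phi(\mu)$.

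**Theorem 1.** *Under (H) the cavity equation has a unique solution $\mu$. For every $I\subset V$ with $|I|=n$,*
$$
\Big\|\mathrm{Law}\big((X_i)_{i\in I}\big)-\bigotimes_{i\in I}\mu_i^X\Big\|_{TV}\le Cn^3\eta,
$$
*where $C$ depends only on $K,L,T$.*

The order in $\eta$ cannot be improved. Take two Brownian particles with $X_1(0)=0$ and $X_2(0)$ a fair sign, and let $h_{12}=\eta\operatorname{sign}X_2(0)$ and $h_{21}=0$. Then $\operatorname{sign}X_1(T)$ and $X_2(0)$ have covariance of order $\eta$. We do not claim that $n^3$ is optimal.

The next statement extends the propagation of dissociatedness of [Z, FZ] to every scaling allowed by (H).

**Corollary 2.** *Assume (H).*

*(a) The joint law of $(X_i)_{i\in I}$ and $(\omega_e)_{e\subset I}$ is within $Cn^2\sqrt\eta$ of $\bigotimes_i\mu_i^X\otimes\bigotimes_e\rho_e$ in total variation.*

*(b) Let $\pi$ be a probability on pairs, let $\pi_*=\max_i\sum_{e\ni i}\pi_e$, and let $|a_e|\le1$ be measurable. Then*
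$$
E\Big|\sum_{e=\{i,j\}}\pi_e\Big(a_e(X_i,X_j,\omega_e)-\int a_e\,d\mu_i^X\,d\mu_j^X\,d\rho_e\Big)\Big|^2\le C(\eta+\pi_*).
$$

### The strong-coupling limit

Let
$$
h_{ij}=\sqrt{p_{ij}}\,J_{ij}\,g_t(X_i,X_j,\omega_{ij})+\kappa_{ij}\,m_t(X_i,X_j,\omega_{ij}),\tag{2}
$$
under the following assumptions.

- $p_{ij}=p_{ji}\ge|\kappa_{ij}|$, $\ \sum_jp_{ij}\le A$, and $|g|,|m|\le A$.
- The $\omega_{ij}$, $i<j$, are i.i.d. with law $\rho$, and $\omega_{ji}=\omega_{ij}^*$ for a $\rho$-preserving involution $*$.
- The pairs $J_e=(J_{ij},J_{ji})$ are independent of each other and of the $\omega_{ij}$, with $EJ_{ij}^2=1$ and $EJ_{ij}J_{ji}=\chi$.
- Either all $J_{ij}$ are centred, or $\int g\,d\rho\equiv0$.

For independent $(Y,W)\sim\nu$ and $\omega\sim\rho$, define the mean field and the Onsager reaction
$$
m^\nu_t(x)=E\,m_t(x,Y,\omega),\qquad
\Lambda^\nu_t(x)=E\Big[g_t(x,Y,\omega)\int_0^tg_s(Y,x,\omega^*)\cdot dW_s\Big].
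$$
Let $G^\nu$ be the centred Gaussian field, indexed by times and paths, with
$$
E[G^\nu_t(x)\otimes G^\nu_s(x')]=E[g_t(x,Y,\omega)\otimes g_s(x',Y,\omega)].
$$
Let $\Psi_i(\nu)$ be the law of a particle with free law $\mu_i^0$ subject to the force
$$
\sum_j\Big(\kappa_{ij}m_t^{\nu_j}+\chi p_{ij}\Lambda_t^{\nu_j}+\sqrt{p_{ij}}\,G_t^{\nu_j}\Big)(X),\tag{3}
$$
where the Gaussian fields are independent. Put
$$
p_*=\max p_{ij},\qquad \varepsilon=p_*+\max_eE\big[|J_e|^2\min(1,p_*|J_e|^2)\big].
$$

**Theorem 3.** *The forces (2) satisfy (H) with $\eta\le Cp_*$. The equation $\bar\mu=\Psi(\bar\mu)$ has a unique solution, and $\|\mu_i^X-\bar\mu_i^X\|_{TV}\le C\sqrt\varepsilon$. Hence*
$$
\Big\|\mathrm{Law}\big((X_i)_{i\in I}\big)-\bigotimes_{i\in I}\bar\mu_i^X\Big\|_{TV}\le C\big(n^3p_*+n\sqrt\varepsilon\big).
$$
*If each $J_e$ has the same law as $-J_e$, then $\sqrt\varepsilon$ can be replaced by $\varepsilon$. The constant depends only on $A,T$.*

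For a fixed law of $J_e$, we have $\varepsilon\to0$ as $p_*\to0$, and $\varepsilon=O(p_*)$ under a fourth moment. Suppose the free laws coincide and the row sums of $p$ and of $\kappa$ are constant. Then $\Psi$ preserves constant families, so $\bar\mu$ solves a single-site equation.

**Adaptive weights.** Consider (1) under the assumptions of [FZ], with standard Borel labels. Suppose $\phi$ is bounded and $\gamma(x,y)=\sigma(x)\tilde\gamma(x,y)$ with $\tilde\gamma$ bounded and measurable. The latter holds if $\sigma\sigma^\top$ is uniformly elliptic.

Put the vertex label in the state, and put the edge labels and $W_{ij},W_{ji}$ in the mark. Let $\mathsf U_t(x,y,\omega)$ be the limit of the dyadic Euler schemes for the weight when this limit exists, and $0$ otherwise. It is non-anticipating, and the proof of [FZ, Lemma 5] shows that $U_{ij}=\mathsf U(X_i,X_j,\omega_{ij})$ almost surely. Thus $\phi(\mathsf U)\tilde\gamma$ can serve as $g$ or as $m$, and Theorem 3 covers:

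- $c_{ij}=J_{ij}/\sqrt{N-1}$ with centred $J_{ij}$, for every such plasticity rule;
- $c_{ij}=1/\sqrt{N-1}$, when $\phi,\alpha$ are odd in $u$, $\beta$ is even in $u$, and the initial weight is symmetric given the vertex labels;
- deterministic $c_{ij}$ with bounded absolute row and column sums, with error $Cn^3\max|c_{ij}|$. For the model of [FZ] this is $Cn^3/N$.

**Spin glasses.** Let the free dynamics be $dX=-U'(X)dt+dB$, confined to a bounded interval as in [BG]. Take $g_t=\beta y_t$, $m=0$, and $p_{ij}=1/D$ on the edges of any $D$-regular graph. The limit is the Sompolinsky–Zippelius equation
$$
dX_t=\Big(-U'(X_t)+G_t+\chi\beta^2\int_0^t\mathcal R(t,s)X_s\,ds\Big)dt+dB_t,
$$
where $EG_tG_s=\beta^2EX_tX_s$ and $\mathcal R(t,s)=\partial_sE[X_tB_s]$. For Gaussian or $\pm1$ couplings the error is $Cn^3/D$, at every temperature. This includes the symmetric Sherrington–Kirkpatrick model ($\chi=1$, $D=N-1$). It also includes the Edwards–Anderson model on high-dimensional tori, uniformly in the side length.

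### The Geman–Hwang conjecture

**Theorem 4.** *Let $f$ be Lipschitz and $S$ bounded and measurable. Consider*
$$
dX_i=\Big(f(X_i)+\sum_{j=1}^NJ^N_{ij}S(X_j)\Big)dt+dB_i
$$
*with i.i.d. initial data of a fixed law. Suppose that for each $N$ the $J^N_{ij}$ are i.i.d., and that $\sum_jJ^N_{1j}$ converges in law to a limit with characteristic function $e^{\psi}$. Then there is a unique law $Q$ of a process $X$, with the given initial law, that solves*
$$
dX_t=(f(X_t)+Z_t)\,dt+dB_t,\qquad
Ee^{\mathrm i\int_0^T\theta_tZ_tdt}=\exp E\,\psi\Big(\int_0^T\theta_tS(X_t)\,dt\Big)\quad(\theta\in L^2),
$$
*where $Z\in L^2[0,T]$ is independent of $(X_0,B)$. For every $n$, $\mathrm{Law}(X_1,\dots,X_n)\to Q^{\otimes n}$ in total variation. In particular the empirical measure converges to $Q$ in probability.*

Degenerate, Gaussian and $\alpha$-stable limits, $0<\alpha<2$, give the three regimes of [To]. We do not address the quenched single-neuron statements also proposed there.

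## 3. Drifts and edges

In Sections 3–5, $C$ depends only on $K,L,T$. Put $R=1+4K\sqrt T$. Error terms evaluated at a time $t\le0$ are read as zero.

We use the following form of Gronwall's lemma. If $x\ge0$ is bounded on $(0,T]$ and
$$
x(t)\le C\big(\alpha+x(t-\delta)+\sqrt\delta\,x(t)\big)\quad\text{for all }t\in(0,T],\ \delta\in(0,1],\tag{4}
$$
then $x\le C'\alpha$. To see this, fix $\delta$ with $C\sqrt\delta\le1/2$ and iterate $\lceil T/\delta\rceil$ times.

A *system* is the law of a finite family of pairs $(X_i,B_i)$, called vertices, such that $(B_i)_i$ is a standard Brownian motion in the joint filtration. A *drift* is a progressively measurable function $v=(v_i(t,X))_i$ of the states, with $v_i\in\mathbb C^d$ and $\|v\|<\infty$, where
$$
\langle u,v\rangle=\sum_i\int_0^Tu_i\cdot v_i\,dt\quad\text{(bilinear)},\qquad \|v\|=\sup_X\langle v,\bar v\rangle^{1/2}.
$$
A function or drift *involves only* a set of vertices if it depends only on their states and, for a drift, has zero components elsewhere. Put
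$$
\mathcal E(v)=\exp\Big(\sum_i\int_0^Tv_i\cdot dB_i-\tfrac12\langle v,v\rangle\Big).
$$
We have
$$
\mathcal E(u+v)=\mathcal E(u)\mathcal E(v)e^{-\langle u,v\rangle},\qquad
|\mathcal E(v)|=\mathcal E(\operatorname{Re}v)\,e^{\langle \operatorname{Im}v,\operatorname{Im}v\rangle/2}.\tag{5}
$$
So $E|\mathcal E(v)|\le e^{\|\operatorname{Im}v\|^2/2}$, and every moment of $\mathcal E(v)$ is bounded in terms of $\|v\|$.

An *observable of horizon $t$* is a variable $a\mathcal E(v)$, where $|a|\le1$ is a function of the states up to time $t$ and $v$ vanishes after $t$. Its *width* is $\|\operatorname{Im}v\|$. The real part of $v$ may be arbitrarily large.

To *apply* a real drift $u$ to a system is to pass to the law of $(X,B-\int u\,dt)$ under the density $\mathcal E(u)$. The result is a system, and
$$
E_{\rm new}[a\mathcal E(v)]=E_{\rm old}[a\mathcal E(v+u)].\tag{6}
$$
Applying $u$ and then $u'$ is the same as applying $u+u'$. By (6), we can always make the $v$ in $\mathcal E(v+u)$ purely imaginary by applying $\operatorname{Re}v$ to the system.

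To *insert an edge of type $e$* between two vertices of a system $\mathcal N$ is to apply $\hat h_e$, evaluated at their states, and to average over a fresh mark. The result $\mathcal N+e$ is a system. Insertions commute with each other and with the application of drifts. Write
$$
\Delta_eE_{\mathcal N}=E_{\mathcal N+e}-E_{\mathcal N},\qquad \hat h_e^{\,t}=\hat h_e\mathbf 1_{[0,t]}.
$$

**Lemma 5 (edge expansion).** *Fix a type $e$, $t\in(0,T]$ and $\delta\in(0,1]$. On an auxiliary probability space, with expectation $\mathbf E$, there are complex numbers $c^1,c^2$ and drifts $u^1,u^2$ involving only the two endpoints, with*
$$
\|u^q\|\le R,\qquad |c^1|\le Cs_e,\qquad |c^2|\le C\sqrt\delta\,s_e .
$$
*The drift $u^1$ vanishes after $t-\delta$, the drift $u^2$ vanishes after $t$, and $c^1=0$ if $t\le\delta$. For every system and every observable of horizon $t$,*
$$
\Delta_eE[a\mathcal E(v)]=\sum_{q=1}^2\mathbf E\big[c^qE[a\mathcal E(v+u^q)]\big]+\int_{r_e>K}E\big[a\mathcal E(v+\hat h_e^{\,t})-a\mathcal E(v)\big]d\rho_e.\tag{7}
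$$

*Proof.* By (6) and the martingale property, the left side equals $\int E[a\mathcal E(v+\hat h^t)-a\mathcal E(v)]\,d\rho_e$. On $\{r\le K\}$, split the increment at time $(t-\delta)^+$. It then suffices to show the following for $0\le\tau<\tau'\le T$ and $\ell=\tau'-\tau$. The variable
$$
\int_{r\le K}\big[\mathcal E(v+\hat h^{\tau'})-\mathcal E(v+\hat h^{\tau})\big]d\rho_e
$$
is an integral of $\mathcal E(v+u)$ against a complex measure that does not depend on $v$ and has mass at most $Cs_e\sqrt\ell$. The drifts $u$ must involve only the endpoints, vanish after $\tau'$, and satisfy $\|u\|\le R$.

Fix a mark with $0<r\le K$. Put $k=\hat h^{\tau'}-\hat h^\tau$ and expand the entire function
$$
F(z,z')=\mathcal E(v+z\hat h^\tau+z'k)=\sum_{m,n\ge0}F_{mn}z^mz'^n .
$$
Take the radii $\varrho=2K/r$ and $\varrho'=2K\sqrt T/(r\sqrt\ell)$, so that $\varrho'\ge\varrho\ge2$. On the torus $|z|=\varrho$, $|z'|=\varrho'$, the added drift has norm at most $4K\sqrt T$. The coefficient $F_{mn}$ is the average of $z^{-m}z'^{-n}F$ over this torus. Therefore
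$$
F(1,1)-F(1,0)-F_{01}=\sum_{m,n\ge1}F_{mn}+\sum_{n\ge2}F_{0n}
$$
is an average of $F$ against a kernel bounded by $6/(\varrho\varrho')\le Cr^2\sqrt\ell$. Integrating over the mark gives mass at most $Cs_e\sqrt\ell$.

The remaining term $F_{01}=\mathcal E(v)\big(\int k\cdot dB-\langle v,k\rangle\big)$ is linear in $k$. By the stochastic Fubini theorem, its integral is the same expression with $\bar k=\int_{r\le K}k\,d\rho_e$ in place of $k$. By (H), $\|\bar k\|\le s_e\sqrt\ell$. This expression is the average of $z^{-1}\mathcal E(v+z\bar k)$ over $|z|=1/(s_e\sqrt\ell)$. That average has mass $s_e\sqrt\ell$ and uses drifts of norm at most one. ∎

Applying (7) once or twice gives, for every observable $f$ of width at most $3R$ and any two edges,
$$
|\Delta_eE f|\le Cs_e,\qquad |\Delta_e\Delta_{e'}E f|\le Cs_es_{e'}.\tag{8}
$$

**Lemma 6 (shortening the horizon).** *Let $a\mathcal E(v)$ be an observable of a system $\mathcal N$, of any horizon and of width at most $R$. Add an independent vertex with law $\nu$. Let $u$ be a drift of the enlarged system that vanishes after $\tau$, with $\|u\|\le R$. There are a system $\mathcal N'$ and an observable $a'\mathcal E(u)$ of horizon $\tau$, neither depending on $\nu$, such that*
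$$
E_{\mathcal N\otimes\nu}[a\mathcal E(v+u)]=e^{3R^2/2}\,E_{\mathcal N'\otimes\nu}[a'\mathcal E(u)].
$$

*Proof.* Apply $\operatorname{Re}v$ to $\mathcal N$, so that $v$ is imaginary. By (5) the integrand is $\xi\,e^{-\langle v,u\rangle}\mathcal E(u)$, where $\xi=a\mathcal E(v)$ is bounded by $e^{R^2/2}$ and depends only on $\mathcal N$. The other two factors depend only on the history up to $\tau$. By independence, we may replace $\xi$ by its conditional expectation given the history of $\mathcal N$ up to $\tau$. This becomes a function of the states once we append to each state of $\mathcal N$ a copy of its Brownian path. ∎

## 4. The cavity equation

For one-particle laws define
$$
d_t(\nu,\tilde\nu)=\sup\big|E_{\mathcal N\otimes\nu}f-E_{\mathcal N\otimes\tilde\nu}f\big|.
$$
The supremum is over all systems $\mathcal N$ and all observables $f$ of the product with horizon $t$ and width at most $R$. For families of laws, take the maximum over $V$. The quantity $d_t$ is bounded and nondecreasing in $t$, and $d_T$ dominates the total variation distance of the state marginals.

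**Lemma 7.** *$d_T$ is a complete metric.*

*Proof.* Observables with deterministic real step functions $v$ determine a law, by uniqueness of Laplace transforms. So $d_T$ is a metric.

Let $(\nu_n)$ be Cauchy. The state marginals converge in total variation and the Brownian marginal is fixed. Hence a subsequence converges weakly to some $\nu$. Independence of the Brownian increments from the joint past passes to the limit, so $\nu$ is a one-particle law.

Fix $\mathcal N$ and $f=a\mathcal E(v)$. We claim that $E_{\mathcal N\otimes\nu_n}f\to E_{\mathcal N\otimes\nu}f$ along the subsequence. This follows from uniform integrability when $a$ is continuous and $v$ is a step process with bounded continuous coefficients. For general $a,v$ we use
$$
E|a\mathcal E(v)-a'\mathcal E(v')|\le C_{\|v\|,\|v'\|}\big(E|a-a'|^2+E\langle v-v',\overline{v-v'}\rangle\big)^{1/2}.
$$
First truncate $v$. Then approximate $(a,v)$ in $L^2$ under $\mathcal N\otimes\nu$ by data of the first kind, with the same uniform bounds. The right side contains only bounded functions of the states, so total variation convergence makes the approximation valid for all large $n$. This proves the claim.

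Consequently $d_T(\nu_n,\nu)\le\sup_{m\ge n}d_T(\nu_n,\nu_m)\to0$. ∎

**Lemma 8.** *For all $t$ and $\delta$,*
$$
d_t(\Phi\nu,\Phi\tilde\nu)\le C\,d_{t-\delta}(\nu,\tilde\nu)+\big(C\sqrt\delta+\tfrac1{16}\big)d_t(\nu,\tilde\nu).\tag{9}
$$
*Any map $\Phi$ satisfying (9) has a unique fixed point $\mu$, and for every $\nu$,*
$$
d_T(\mu,\nu)\le C\,d_T(\Phi\nu,\nu).\tag{10}
$$

*Proof.* Change the laws of the leaves one at a time. For leaf $j$, expand its edge by (7), in the system where that leaf is isolated. By Lemma 6, the terms $q=1,2$ change by at most $Cs_{ij}(d_{t-\delta}+\sqrt\delta\,d_t)$. Since $\hat h$ is real, $a\mathcal E(v+\hat h^t)$ still has width at most $R$. So the last term of (7) changes by at most $\rho_{ij}(r_{ij}>K)\,d_t$. Summing over $j$ gives (9).

Choose $\delta$ with $C\sqrt\delta\le3/16$, and then $\lambda$ with $Ce^{-\lambda\delta}\le1/4$. Then $\Phi$ is a $\frac12$-contraction for the metric $\sup_te^{-\lambda t}d_t$, which is equivalent to $d_T$. ∎

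From now on $\mu$ is the solution of the cavity equation.

## 5. Proof of Theorem 1

### Networks

A *network of order $k$* is built as follows. Choose $O\subset V$ with $|O|\le k$, and call $U=V\setminus O$ the *bulk*. Start from these independent pieces:

- an arbitrary system, called the *exterior*;
- the vertices $j\in U$, with laws $\mu_j^0$;
- a *twin* $j'$ of each $j\in U$, with law $\mu_j$.

Insert all edges inside $U$. For each $(o,j)\in O\times U$, insert at most one edge of type $\{o,j\}$ between some exterior vertex and $j$. The twins stay isolated.

Applying a real drift that involves only the exterior preserves this class, because it commutes with the insertions.

For an expression $f$, let $D_jf$ be $f$ minus the same expression with vertex $j$ replaced by $j'$. *Weights* are numbers $0\le w_j\le\eta$ with $\sum_jw_j\le L$. Define
$$
\begin{aligned}
\mathrm{Bias}_k(t)&=\sup\big|E\,D_l[a\mathcal E(v)]\big|,\\
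\mathrm{Var}_k(t)&=\sup E\Big|\sum_{j\in U}w_jD_j[a_j\mathcal E(u_j)]\Big|^2,\\
\mathrm{Cov}_k(t)&=\sup\Big|E\sum_{j\in U\setminus l}w_jD_lD_j[a_j\mathcal E(v+u_j)]\Big|.
\end{aligned}
$$
The suprema run over networks of order $k$, vertices $l\in U$, weights, and data of horizon $t$, subject to these rules:

- $a$ and $v$ involve only the exterior and $l$. We require $\|\operatorname{Im}v\|\le R$ in $\mathrm{Bias}$ and $\|\operatorname{Im}v\|\le2R$ in $\mathrm{Cov}$.
- $u_j$ involves only the exterior and $j$, and $\|u_j\|\le R$.
- $a_j$ involves only the exterior and $j$ in $\mathrm{Var}$. In $\mathrm{Cov}$ it may also involve $l$.

All three quantities are bounded by $C$, uniformly in $k$.

### Decoupling one vertex

Fix a network of order $k$ and $l\in U$. Let $F$ be either $a\mathcal E(v)$ as in $\mathrm{Bias}$, or $\sum_{j\ne l}w_jD_j[a_j\mathcal E(v+u_j)]$ as in $\mathrm{Cov}$. Let $F^m$ be $F$ without the summand $j=m$; in the first case $F^m=F$. Put
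$$
\nabla_m=\Delta_{\{l,m\}}-\Delta_{\{l,m'\}},
$$
where both edges have type $\{l,m\}$.

**Lemma 9.** *We have*
$$
|E\,D_lF|\le C(k+1)\eta+2\sup_{\mathcal N,\tilde F}\Big|\sum_{m\in U\setminus l}\nabla_mE_{\mathcal N}\tilde F^m\Big|.
$$
*Here $\tilde F$ is either $F$ or $F$ with $l$ replaced by $l'$. The network $\mathcal N$ has order $k+1$ and bulk $U\setminus l$, and its exterior contains the old exterior vertices together with $l$ and $l'$.*

*Proof.* Delete the edges between $l$ and the exterior. For each $o\in O$, attach to $l$ a new leaf with law $\mu_o$, by an edge of type $\{l,o\}$. By (8), this changes $E\,D_lF$ by at most $Ck\eta$.

For each $m\in U\setminus l$, introduce a new independent leaf $m^\circ$ with law $\mu_m$. Independently for each $m$, keep the edge $\{l,m\}$ with probability $\theta$, and otherwise replace it by an edge of the same type from $l$ to $m^\circ$. Count $l$, $l'$ and the leaves as exterior. Each outcome is then a network $\mathcal N$ as in the statement. Let $\varphi(\theta)$ be the average of $E_{\mathcal N}D_lF$ over these choices.

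At $\theta=0$ the vertex $l$ is the centre of a full star, so its law is $\Phi_l(\mu)=\mu_l$. It is independent of the old exterior, of $U\setminus l$ and of the twins. Thus $l$ and $l'$ can be exchanged, and $\varphi(0)=0$.

Let $\mathcal N^{-m}$ be $\mathcal N$ without the edge corresponding to $m$. Then $\varphi'(\theta)$ is the average of
$$
\sum_m\big(\Delta_{\{l,m\}}-\Delta_{\{l,m^\circ\}}\big)E_{\mathcal N^{-m}}D_lF .
$$
We make three changes to the $m$-th term.

1. Replace $F$ by $F^m$. By (8) this costs at most $C\eta s_{lm}$.
2. Replace $m^\circ$ by $m'$. This changes nothing: both are isolated in $\mathcal N^{-m}$, both have law $\mu_m$, and neither occurs in $D_lF^m$.
3. Replace $\mathcal N^{-m}$ by $\mathcal N$. By the second bound in (8) this costs at most $Cs_{lm}^2$.

The total cost is at most $C\eta$. Integrating over $\theta$ and separating the two terms of $D_l$ proves the lemma. ∎

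Expand each $\nabla_m$ by (7), with the pairs $(c_m^q,u_m^q)$ defined on a product space. For an observable of horizon $t$ involving neither $m$ nor $m'$, we get
$$
\nabla_mE[a\mathcal E(v)]=\sum_{q=1}^2\mathbf E\big[c_m^q\,E\,D_m[a\mathcal E(v+u_m^q)]\big]+\int_{r_{lm}>K}E\,D_m[a\mathcal E(v+\hat h^{\,t}_{lm})]\,d\rho_{lm}.\tag{11}
$$
The numbers $(s_{lm})_m$ are weights in the sense above.

### Self-averaging

**Proposition 10.** $\mathrm{Var}_k(T)+\mathrm{Cov}_k(T)\le C(k+1)\eta$.

*Proof.* Expand the square in $\mathrm{Var}$. The diagonal contributes at most $C\sum_jw_j^2\le C\eta$. For $j\neq l$,
$$
a_l\mathcal E(u_l)\,\overline{a_j\mathcal E(u_j)}=a_l\bar a_je^{\langle u_l,\bar u_j\rangle}\mathcal E(u_l+\bar u_j),
$$
and the coefficient is bounded by $e^{R^2}$. Hence
$$
\mathrm{Var}_k(t)\le C\eta+C\,\mathrm{Cov}_k(t).\tag{12}
$$

To bound $\mathrm{Cov}_k(t)$, use Lemma 9 and (11). In the new network, $v$ involves only the exterior, and $a_j$ involves only the exterior and $j$.

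For fixed $m$ and a fixed mark, the last term of (11) produces
$$
E\sum_{j\ne l,m}w_jD_mD_j\big[a_j\mathcal E(v+\hat h^{\,t}_{lm}+u_j)\big].
$$
The drift $v+\hat h^{\,t}_{lm}$ involves only the exterior and $m$, and it has the same imaginary part as $v$. So this expression is bounded by $\mathrm{Cov}_{k+1}(t)$. By (H), these terms contribute at most $\mathrm{Cov}_{k+1}(t)/16$ in total.

For the terms $q=1,2$, apply $\operatorname{Re}v$ to the exterior. Then $v$ is imaginary and $|\mathcal E(v)|\le e^{2R^2}$. The drift $u_j$ acts on the old exterior and $j$, while $u_m^q$ acts on $l$ and $m$. So $\langle u_j,u_m^q\rangle=0$ for $j\ne m$, and (5) gives
$$
D_mD_j[a_j\mathcal E(v+u_j+u_m^q)]=\mathcal E(v)\;D_j\big[a_je^{-\langle v,u_j\rangle}\mathcal E(u_j)\big]\;D_m\big[e^{-\langle v,u_m^q\rangle}\mathcal E(u_m^q)\big].
$$
Multiply by $w_jc_m^q$ and sum over $j\ne m$. Adding the diagonal terms of the right side changes the expectation by at most $C\sum_mw_ms_{lm}\le C\eta$. We obtain $E[\mathcal E(v)\,\Xi\,\Xi^q]$, where
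$$
\Xi=\sum_jw_jD_j\big[a_je^{-\langle v,u_j\rangle}\mathcal E(u_j)\big],\qquad
\Xi^q=\sum_mc_m^qD_m\big[e^{-\langle v,u_m^q\rangle}\mathcal E(u_m^q)\big].
$$
Up to bounded factors, these are sums as in $\mathrm{Var}_{k+1}$. Therefore
$$
E|\Xi|^2\le C\,\mathrm{Var}_{k+1}(t),\qquad E|\Xi^1|^2\le C\,\mathrm{Var}_{k+1}(t-\delta),\qquad E|\Xi^2|^2\le C\delta\,\mathrm{Var}_{k+1}(t).
$$

Put $x(t)^2=\sup_k\mathrm{Var}_k(t)/(k+1)$ and $y(t)=\sup_k\mathrm{Cov}_k(t)/(k+1)$. Both are bounded. By Cauchy–Schwarz and $(k+2)/(k+1)\le2$,
$$
y(t)\le C\eta+\tfrac14y(t)+Cx(t)\big(x(t-\delta)+\sqrt\delta\,x(t)\big).
$$
Together with (12), this gives
$$
x(t)^2\le C\eta+Cx(t)\big(x(t-\delta)+\sqrt\delta\,x(t)\big).
$$
So $x$ satisfies (4) with $\alpha=\sqrt\eta$. Hence $x^2\le C\eta$, and then $y\le C\eta$. ∎

### The bias

**Proposition 11.** $\mathrm{Bias}_k(T)\le C(k+1)^2\eta$.

*Proof.* Use Lemma 9 and (11) with $\tilde F=a\mathcal E(v)$, which involves only the new exterior. The last term of (11) contributes at most $\mathrm{Bias}_{k+1}(t)/16$.

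The terms $q=1$ and $q=2$ are, respectively, $C$ and $C\sqrt\delta$ times averages of expressions $E_{\mathcal N}H$, where
$$
H=\sum_mw_mD_m[z_ma\,\mathcal E(v+u_m)],\qquad w_m=s_{lm},\quad |z_m|\le1.
$$
Here $\|u_m\|\le R$, and $u_m$ vanishes after $\tau$, with $\tau=t-\delta$ and $\tau=t$ respectively. We claim that
$$
|E_{\mathcal N}H|\le C(k+1)^2\eta+C\,\mathrm{Bias}_{k+1}(\tau).\tag{13}
$$

To prove this, we detach the exterior from the bulk. Take an edge of type $e=\{o,j\}$ from the exterior to a bulk vertex $j$. Redirect it to a new leaf with law $\mu_j$, and count that leaf as exterior. The result is again a network of order $k+1$.

To estimate the change in $EH$, first drop the summand $m=j$. This costs at most $C\eta s_e$. The new leaf may then be replaced by the twin $j'$. By (7), what remains is a mixture, of mass at most $Cs_e$, of expressions
$$
E\sum_{m\ne j}w_mD_jD_m[z_ma\,\mathcal E(v+u+u_m)],
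$$
taken in the network without that edge. The drift $v+u$ involves only the exterior and $j$, and $\|\operatorname{Im}(v+u)\|\le2R$. So each expression is bounded by $\mathrm{Cov}_{k+1}(T)\le C(k+1)\eta$.

The numbers $s_e$ of all edges between the exterior and the bulk sum to at most $(k+1)L$. Redirecting all of them therefore costs at most $C(k+1)^2\eta$. Afterwards the exterior is independent of the bulk and the twins. Lemma 6 then bounds the expectation of the $m$-th summand of $H$ by $Cw_m\mathrm{Bias}_{k+1}(\tau)$. This proves (13).

We have shown that
$$
\mathrm{Bias}_k(t)\le C(k+1)^2\eta+\tfrac18\mathrm{Bias}_{k+1}(t)+C\,\mathrm{Bias}_{k+1}(t-\delta)+C\sqrt\delta\,\mathrm{Bias}_{k+1}(t).
$$
Since $(k+2)^2/(k+1)^2\le4$, the function $\sup_k\mathrm{Bias}_k(t)/(k+1)^2$ satisfies (4) with $\alpha=\eta$. ∎

*Proof of Theorem 1.* Existence and uniqueness follow from Lemma 8. Let $I=\{i_1,\dots,i_n\}$. With twins added, the particle system is a network of order $k$ with exterior $\{i_1,\dots,i_k\}$. Take $l=i_{k+1}$ and $v=0$ in Proposition 11. This gives
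$$
\big\|\mathrm{Law}(X_{i_1},\dots,X_{i_{k+1}})-\mathrm{Law}(X_{i_1},\dots,X_{i_k})\otimes\mu^X_{i_{k+1}}\big\|_{TV}\le C(k+1)^2\eta .
$$
Sum over $k<n$. ∎

*Proof of Corollary 2.* For a fixed mark, $E|\mathcal E(\hat h_e)-1|\le C\min(1,r_e)$ in any system. By (H), $\int\min(1,r_e)\,d\rho_e\le C\sqrt\eta$.

(a) Switching off the forces inside $I$ changes the joint law of paths and marks by at most $Cn^2\sqrt\eta$. Afterwards the marks inside $I$ are independent of the paths. Theorem 1 then gives the bound $C(n^2\sqrt\eta+n^3\eta)$. This suffices, since the claim is trivial when $n\sqrt\eta>1$.

(b) Write the centred summand as $\bar a_e(X_i,X_j)+\tilde a_e(X_i,X_j,\omega_e)$, where $\bar a_e$ is its average over the mark. Let $e,e'$ be disjoint. Theorem 1 with $n=4$ gives $|E\bar a_e\bar a_{e'}|\le C\eta$. Let $E^-$ denote expectation in the system without $e$ and $e'$. Since $\int\tilde a_e\,d\rho_e=0$,
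$$
E\tilde a_e\tilde a_{e'}=\iint E^-\big[\tilde a_e\tilde a_{e'}(\mathcal E(\hat h_e)-1)(\mathcal E(\hat h_{e'})-1)\big]d\rho_e\,d\rho_{e'}.
$$
The integrand is bounded by $C\min(1,r_e)\min(1,r_{e'})$. This follows from Cauchy–Schwarz if $r_e,r_{e'}\le1$, and otherwise by using the exponential of a large force as a change of measure. So $|E\tilde a_e\tilde a_{e'}|\le C\eta$.

Intersecting pairs have $\pi\otimes\pi$-mass at most $2\pi_*$. Expanding the squares of $\sum_e\pi_e\bar a_e$ and $\sum_e\pi_e\tilde a_e$ separately proves (b). ∎

## 6. Proof of Theorem 3

Constants now depend on $A,T$.

**Checking (H).** Fix an edge and write $p=p_{ij}$. Split $\hat h=u+u'$ into its $g$-part and its $m$-part. For a large constant $C_1$, the envelope $r=C_1\sqrt p\,(1+|J_e|)$ satisfies $|u|+|u'|\le r$ and $|u'|\le r^2$. Also $Er^2\le Cp$ and $|E\hat h|\le Cp$. Markov's inequality gives (H) for large $K$, with $s_e=Cp$. Moreover
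$$
E[r^2\min(1,r^2)]\le Cp\,\varepsilon,\qquad E[r^2\min(1,r)]\le Cp\sqrt\varepsilon,\tag{14}
$$
where the second bound follows from the first by Cauchy–Schwarz.

**The force (3).** We take a jointly measurable version of $\Lambda^\nu$. It is non-anticipating and bounded by $A^2\sqrt T$.

Let $(e_n)$ be an orthonormal basis of $L^2(\nu^X\otimes\rho)$, and expand $g_t(x,y,\omega)=\sum_ne_n(y,\omega)g^n_t(x)$. Define $G^\nu=\sum_n\zeta_ng^n$ with i.i.d. standard normal $\zeta_n$, setting it to zero where the series diverges.

If $X$ is independent of $\zeta$, then $G^\nu_t(X)$ is conditionally Gaussian with total variance at most $A^2$. By Jensen's inequality, Novikov's condition holds on short intervals. So the Girsanov density is a martingale [KS, Corollary 3.5.14]. Such forces can therefore be applied to any system, and (6) and commutativity remain valid.

**Replacing one edge.** Let $a\mathcal E(v)$ be an observable of width at most $R$ of a system $\mathcal N$ containing the vertex $i$. We compare two operations:

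- (A) attach to $i$, by an edge of type $\{i,j\}$, an independent leaf $(Y,W)\sim\nu$;
- (B) apply to $i$ the force $\sqrt p\,G^\nu+\gamma_0$, where $\gamma_0=\kappa_{ij}m^\nu+\chi p\Lambda^\nu$.

As before, we may assume $v$ is imaginary, so that $a\mathcal E(v)$ is bounded. Put
$$
\ell_t(u)=\int_0^tu\cdot(dB-v\,ds),\qquad \ell=\ell_T,\qquad
q(u)=\tfrac12\big(\ell(u)^2-\langle u,u\rangle\big)=\int_0^T\ell_t(u)\,d\ell_t(u).
$$
Then
$$
\mathcal E(v+zu+z^2u')=\mathcal E(v)\big(1+z\,\ell(u)+z^2(q(u)+\ell(u'))+\cdots\big).
$$

For (A), fix the marks and let $F(z)=E[a\mathcal E(v+zu+z^2u')]=\sum_nF_nz^n$. This function is bounded by $C$ on $|z|\le2/r$ and on the real axis. Cauchy's estimates give
$$
\begin{aligned}
|F(1)-F_0-F_1-F_2|&\le Cr^2\min(1,r),\\
\big|\tfrac12(F(1)+F(-1))-F_0-F_2\big|&\le Cr^2\min(1,r^2).
\end{aligned}\tag{15}
$$
The centring assumption makes the mean of $F_1$ zero. If $J_e$ is symmetric in law, then $F(1)$ and $F(-1)$ have the same mean.

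To compute the mean of $F_2$, put $\tilde B=B_i-\int v_i\,dt$. Then
$$
\ell_t(u)=\sqrt p\Big(J_{ij}\int_0^tg_s(X_i,Y,\omega)\cdot d\tilde B_s+J_{ji}\int_0^tg_s(Y,X_i,\omega^*)\cdot dW_s\Big).
$$
Condition on the variables of $\mathcal N$, and average over the leaf and the marks. Terms whose outer integral is against $W$ have mean zero. By the stochastic Fubini theorem, $\ell(u')$ contributes $\ell(\kappa_{ij}m^\nu)$, and the mixed term of $q(u)$ contributes $\ell(\chi p\Lambda^\nu)$.

The remaining term is $p$ times the average of $q(g(X_i,Y,\omega))$. The quadratic form $q$ is continuous from $L^2(dt\otimes dP)$ to $L^1$, and the $e_n$ are orthonormal, so this average is $\sum_nq(g^n)$. Hence the mean of $F_2$ is
$$
E\Big[a\mathcal E(v)\Big(\ell(\gamma_0)+p\sum_nq(g^n)\Big)\Big].\tag{16}
$$

For (B), let $\tilde F(z)=E[a\mathcal E(v+z\sqrt p\,G^\nu+z^2\gamma_0)]$, where the expectation includes $\zeta$. For any adapted, a.s. square-integrable $w$, Cauchy–Schwarz and the supermartingale property of $\mathcal E(4\operatorname{Re}w)$ give
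$$
E|\mathcal E(w)|^2\le\big(Ee^{6\langle w,\bar w\rangle}\big)^{1/2}.
$$
Since $|\gamma_0|\le Cp$, it follows that $\tilde F$ is analytic and bounded by $C$ on $|z|\le c/\sqrt p$, for some $c=c(A,T)>0$. The function $\tilde F$ is even and $\tilde F(0)=F_0$. Its $z^2$-coefficient is (16), because the $\zeta_n$ are orthonormal. So for $p\le c^2/4$, the value $\tilde F(1)$ equals $F_0$ plus (16), up to $O(p^2)$.

By (14) and (15), the results of (A) and (B) differ by at most $Cp\sqrt\varepsilon$, or by $Cp\,\varepsilon$ in the symmetric case. Replacing the edges of the star one at a time gives
$$
\sup_\nu d_T(\Phi\nu,\Psi\nu)\le C\sqrt\varepsilon\qquad(\text{respectively }C\varepsilon).\tag{17}
$$
If $p_*>c^2/4$, then (17) is trivial because $d_T$ is bounded.

**Conclusion.** Replace each leaf $j$ of a star by $M$ independent leaves of the same law. Give them parameters $p_{ij}/M$ and $\kappa_{ij}/M$, and use pairs of fair signs with correlation $\chi$ as couplings. This leaves the law of the force (3) unchanged.

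The resulting maps $\Phi^{(M)}$ satisfy (9) uniformly in $M$, since the proof of (9) uses only the row sums in (H). By (17) they converge to $\Psi$. So $\Psi$ satisfies (9) and has a unique fixed point $\bar\mu$. Finally, (10) gives
$$
d_T(\mu,\bar\mu)\le C\,d_T(\Phi\bar\mu,\Psi\bar\mu).
$$
Now (17) and Theorem 1 complete the proof. ∎

## 7. Proof of Theorem 4

Write $J=J^N_{12}$, and let $\varphi_N$ be its characteristic function. We use three standard consequences of the convergence of i.i.d. row sums [Ka, Chapter 15]:

- $N(\varphi_N-1)\to\psi$ locally uniformly;
- $\limsup_NNP(|J|>M)\to0$ as $M\to\infty$;
- for each $M$, the sequences $NE[J^2;|J|\le M]$ and $NE[J;|J|\le M]$ are bounded.

Include the self-coupling $J_{ii}S(X_i)$ in the free law, and take $r_{ij}=\sqrt2\,\|S\|_\infty\max(|J_{ij}|,|J_{ji}|)$. For large $N$, (H) holds with fixed $K,L$ and $\eta=O(1/N)$. By symmetry, the cavity solution is a single law $\mu_N=\Phi_N(\mu_N)$. We now fix a one-particle law $\nu$ and compute $\lim_N\Phi_N(\nu)$.

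**Removing the reaction of the leaves.** Since $J_{ij}$ and $J_{ji}$ are independent, an edge of the star is the composition of two one-way edges. The edge $e^+$ acts on the centre and $e^-$ acts on the leaf. Each satisfies the first line of (H) with $s=O(1/N)$.

Let $f_0$ be an observable of width at most $R$ that does not involve the leaf. When the leaf is isolated, $\Delta_{e^-}Ef_0=0$, because the Girsanov density on the leaf has conditional mean one given the other vertices. Hence, by (8),
$$
\big|E_{\mathcal N+e^++e^-}f_0-E_{\mathcal N+e^+}f_0\big|=|\Delta_{e^+}\Delta_{e^-}E_{\mathcal N}f_0|\le C/N^2 .
$$
Thus, up to $O(1/N)$ in $d_T$, the law $\Phi_N(\nu)$ is obtained from the equation $dX=f(X)dt+dB$ by applying the force $J_{11}S(X)+H_N$. Here
$$
H_N=\sum_{j=2}^NJ_{1j}S(Y_j),
$$
and the $Y_j$ are i.i.d. with law $\nu^X$.

**Convergence of $H_N$.** For $\theta\in L^2[0,T]$,
$$
Ee^{\mathrm i\langle\theta,H_N\rangle}=\big(E\varphi_N(\langle\theta,S(Y)\rangle)\big)^{N-1}\longrightarrow\exp E\psi(\langle\theta,S(Y)\rangle).
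$$
Let $\Pi_m$ be the projection onto the orthogonal complement of the first $m$ vectors of an orthonormal basis of $L^2[0,T]$. Let $H_N^M$ be the sum restricted to the terms with $|J_{1j}|\le M$. Then $P(H_N\ne H_N^M)\le NP(|J|>M)$, and
$$
E\|\Pi_mH_N^M\|_{L^2}^2\le C_M\,E\|\Pi_mS(Y)\|_{L^2}^2\xrightarrow[m\to\infty]{}0
$$
uniformly in $N$. Since finite-dimensional projections converge, $H_N$ converges in law in $L^2[0,T]$. Its limit $Z^\nu$ has the characteristic functional above.

Let $\Psi(\nu)$ now denote the law of $(X,B)$ for $dX=(f(X)+Z^\nu)dt+dB$, with $Z^\nu$ independent of $(X_0,B)$.

**Convergence in $d_T$.** For real drifts $u,u'$ and any observable of width at most $R$,
$$
\big|E[a\mathcal E(v+u)]-E[a\mathcal E(v+u')]\big|\le C\min(1,\|u-u'\|).
$$
Indeed, $z\mapsto E[a\mathcal E(v+u+z(u'-u))]$ is analytic and bounded by $C$ on the strip $|\operatorname{Im}z|\le1/\|u-u'\|$, so Cauchy's estimate applies.

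Couple $H_N$ and $Z^\nu$ by Skorokhod's theorem, and use that $J_{11}\to0$ in probability. We obtain $d_T(\Phi_N\nu,\Psi\nu)\to0$ for every $\nu$.

**Conclusion.** The maps $\Phi_N$ satisfy (9) uniformly, so $\Psi$ does too. It therefore has a unique fixed point $\bar\mu$. The fixed points of $\Psi$ are exactly the laws of $(X,B)$ for solutions of the limit equation. So $Q=\bar\mu^X$ exists and is unique. By (10),
$$
d_T(\mu_N,\bar\mu)\le C\,d_T(\Phi_N\bar\mu,\Psi\bar\mu)\to0 .
$$
Theorem 1 now gives $\mathrm{Law}(X_1,\dots,X_n)\to Q^{\otimes n}$ in total variation. Convergence of the empirical measure follows by exchangeability [Sz, Proposition I.2.2]. ∎
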